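\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\low}{\rho_{\rm low}}
\newcommand{\mf}{T_{\rm mf}}

\title[Condensation for a hard-core gas with long jumps]
{Bose--Einstein condensation for a hard-core\\ lattice gas with long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study hard-core bosons on the $d$-dimensional discrete torus, with a hopping amplitude that decays like $|z|^{-\alpha}$. For every $d\ge1$ and $\alpha\in(d,2d)$ we prove Bose--Einstein condensation in the thermodynamic limit at positive temperature. It holds at all small densities. If the hopping is sufficiently spread out, it holds at any prescribed density and at any prescribed temperature below the mean-field critical one. Earlier proofs for this gas use reflection positivity and require half filling. Ours is a multi-scale argument, modelled on one devised for the exclusion process with long jumps.
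\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deriving Bose--Einstein condensation from the Hamiltonian of an interacting gas is one of the oldest questions of quantum statistical mechanics. One has to show that a positive fraction of the particles occupies a single one-particle state when the volume tends to infinity at fixed density and temperature. The simplest interacting model is the lattice gas of \cite{MM}, in which bosons hop between the sites of a lattice and no site can hold two of them. It is equivalent to the spin-$\frac12$ XY model in a field perpendicular to the plane of the interaction. The field fixes the density $\rho\in(0,1)$ and vanishes only at $\rho=\frac12$.

In this work the amplitude $p(z)$ of a jump $z$ is of order $|z|^{-\alpha}$, with $\alpha=d+\gamma$ and $\gamma>0$. The Hamiltonian is then a close relative of the generator $\mathcal L$ of the symmetric exclusion process with long jumps: in the occupation basis it equals
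\begin{equation}\label{sep}
-\mathcal L+2\sum_{\{x,y\}}p(x-y)\,n_xn_y ,
\end{equation}
where $n_x\in\{0,1\}$ is the number of particles at $x$. The operator $-\mathcal L$ alone is the Heisenberg ferromagnet. The second term reduces the symmetry from $SU(2)$ to $U(1)$.

At half filling, condensation for nearest-neighbour jumps was proved in \cite{DLS} for $d\ge3$ at low temperature, and in \cite{KLS} for the ground state in $d\ge2$. A staggered potential is allowed in \cite{ALSSY}, and certain long-range kernels are covered by the theory of \cite{FILS}. All these proofs use reflection positivity, which is lost when $\rho\ne\frac12$. To remove this restriction is a long-standing open problem; see \cite{LSSY}. On the complete graph the model was solved at every density in \cite{To,Pe}. For dilute continuum gases, energy estimates give condensation in boxes whose size is tied to the density \cite{LS,Fo}. More recently, spontaneous magnetization of the nearest-neighbour Heisenberg ferromagnet in $d\ge3$ was obtained in \cite{OAI}. That result concerns the $SU(2)$-invariant model, without the second term of \eqref{sep}.

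Our aim is to prove condensation away from half filling when the jumps are long. The results are summarized in Table \ref{tab} and stated in Theorems \ref{thm:dilute} and \ref{thm:spread}. To our knowledge they are the first of this kind for the hard-core gas with a fixed summable hopping on $\ZZ^d$. In dimensions one and two the range $\alpha<2d$ is optimal. In dimension three it includes nearest-neighbour hopping plus an arbitrarily weak tail $|z|^{-\alpha}$ with $5<\alpha<6$, whose dispersion relation is quadratic. Jumps of finite range are not covered.

\begin{table}[ht]
\begin{tabular}{llll}
Hopping & Exponent & Density & Temperature\\ \hline
$p(z)\asymp|z|^{-d-\gamma}$ & $0<\gamma<\min(d,2)$ & small & $T\le c\rho^{\gamma/d}$\\
$p(z)\asymp|z|^{-d-\gamma}$ & $2\le\gamma<d$ & small & $T\le\rho$\\
spread out & $0<\gamma<d$ & any & below the mean-field value\\
spread out & $d\le\gamma<2d$ & any & ground states\\[4pt]
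\end{tabular}
\caption{Regimes in which condensation is proved.}\label{tab}
\end{table}

The hard part is to pass from coherence in a box of fixed size, which energy estimates provide, to coherence in the whole system. We take the scheme from Bernardin, Cardoso, Gon\c calves and Scotta \cite[Sections 5.2 and 5.3]{BCGS}. To identify the boundary conditions of a fractional hydrodynamic equation, they double a box repeatedly. Each doubling is paid for, through an entropy bound, by averaging over two-step moves whose length is comparable to the size $\ell$ of the box. They have $d=1$ and $\gamma>1$, and their errors, of order $\ell^{\gamma-1}$, are dominated by the largest box. We use the scheme for $\gamma<d$. The errors are then powers of $\ell^{\gamma-d}$, the smallest box dominates, and the doubling can go on indefinitely. A summable loss of order at each scale is also the mechanism of Dyson's proof for the Ising chain \cite{Dy}.

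A further difficulty is that the moving particle lemma of \cite{BCGS} is of no direct use here. It would bound the error by the energy, which is extensive, whereas the long jumps between two boxes carry an energy of order $\ell^{d-\gamma}$ only. The Griffiths inequality used in \cite{Dy} is not available either. We replace both by Lemma \ref{lem:align}. We measure the phases of two boxes, gently enough to keep the energy almost unchanged, and then twist the long jumps between the boxes according to the outcome. Misaligned boxes would allow the twist to lower the free energy, which the diamagnetic inequality \cite{Si} forbids.

Section \ref{sec:results} contains the model, the two main theorems and a finite-size criterion for condensation. In Section \ref{sec:main} we deduce the theorems from the criterion. The criterion is proved in Section \ref{sec:crit}, using the technical lemmas collected in Section \ref{sec:tech}.

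\section{Statement of results}\label{sec:results}

\subsection{The model}
Let $d\ge1$ and $\Lambda=(\ZZ/L\ZZ)^d$. We write $|\cdot|$ for the supremum norm, and use the induced distance on $\Lambda$. Let $p$ be a symmetric probability on $\ZZ^d$ with $p(0)=0$ and $p(z)>0$ for $z\neq0$. On $\Lambda$ put $p_L(0)=0$ and $p_L(x)=\sum_{z\equiv x}p(z)$ for $x\ne0$. The total mass $\bar p=\sum_xp_L(x)$ is at most $1$ and tends to $1$ as $L\to\infty$.

The Hilbert space is $(\mathbb C^2)^{\otimes\Lambda}$. The operator $a_x$ acts at site $x$ by $a_x|1\rangle=|0\rangle$ and $a_x|0\rangle=0$. Operators at different sites commute. With $n_x=a_x^*a_x$ and $N=\sum_xn_x$, define
\begin{equation}\label{H}
H=K-\mu N,\qquad K=\sum_{\{x,y\}}p_L(x-y)\,h_{xy},\qquad h_{xy}=(a_x-a_y)^*(a_x-a_y),
\end{equation}
the sum being over unordered pairs of distinct sites. Equivalently,
\[
K=\bar pN-Q,\qquad Q=\sum_{x\ne y}p_L(x-y)\,a_x^*a_y .
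\]
The Gibbs state at temperature $T>0$ is $\omega=e^{-H/T}/\Tr e^{-H/T}$, and $\av{O}=\Tr\omega O$. Given $L$, $T$ and $\rho\in(0,1)$, we always take for $\mu$ the unique value such that $\av N=\rho|\Lambda|$. The state $\omega$ is translation invariant and commutes with $N$. In particular $\av{n_x}=\rho$ and $|\av{a_x^*a_y}|\le\rho$. The \emph{condensate density} is
\[
\rho_0=\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\av{a_x^*a_y}.
\]
Condensation means that $\rho_0$ stays bounded away from zero as $L\to\infty$.

\subsection{Notation}
We write $f\lesssim g$ when $f\le Cg$, and $f\asymp g$ when also $g\lesssim f$. Each section says what $C$ may depend on. The negative part of $s\in\RR$ is $s_-=\max(-s,0)$.

For $k\in\frac{2\pi}L\ZZ^d\cap(-\pi,\pi]^d$ let $\hat a_k=|\Lambda|^{-1/2}\sum_xe^{ik\cdot x}a_x$ and $\nu(k)=\av{\hat a_k^*\hat a_k}\geq0$. Then
\[
\sum_k\nu(k)=\rho|\Lambda|,\qquad \av K=\sum_k\varepsilon(k)\nu(k),\qquad
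\varepsilon(k)=\sum_{z\in\ZZ^d}p(z)(1-\cos k\cdot z).
\]
For a length $\ell>0$ (with $\ell\ge1$ in the last definition) we set
\[
\low(\ell)=\frac1{|\Lambda|}\sum_{|k|\le1/(4d\ell)}\nu(k),\qquad
e(\ell)=\sum_zp(z)\min\Big(1,\frac{|z|^2}{\ell^2}\Big),\qquad
p_*(\ell)=\min_{0<|z|\le\ell}p(z).
\]

For $u:\Lambda\to\RR$ let $\mathcal E(u)=\sum_{\{x,y\}}p_L(x-y)(u(x)-u(y))^2$ and
\[
a(u)=\sum_xu(x)a_x,\qquad X(u)=a(u)+a(u)^*,\qquad Y(u)=-i\big(a(u)-a(u)^*\big).
\]
The operators $X(u)$ commute with each other, so we can treat them as random variables under $\omega$. The $Y(u)$ also commute with each other. We have
\begin{equation}\label{comm}
[a(u),a(v)^*]=\sum_xu(x)v(x)(1-2n_x),\qquad \big\|[a(u),a(v)^*]\big\|\le\|u\|_2\|v\|_2 .
\end{equation}
Since $\av{a(u)^2}=0$, it follows that
\begin{equation}\label{X2}
\av{a(u)^*a(u)}\le\av{X(u)^2}\le2\av{a(u)^*a(u)}+\|u\|_2^2 .
\end{equation}

We use the following standard properties of the entropy $S(\sigma)=-\Tr\sigma\log\sigma$; see \cite{We}. It is concave, unitarily invariant and subadditive. For a mixture of $J$ states, $S(\sum_j\pi_j\sigma_j)\le\sum_j\pi_jS(\sigma_j)+\log J$. Finally, the Gibbs variational principle states that $S(\sigma)-\Tr\sigma B\le\log\Tr e^{-B}$ for self-adjoint $B$, with equality when $\sigma$ is proportional to $e^{-B}$.

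\subsection{Condensation}

\begin{thm}[Dilute gas]\label{thm:dilute}
Let $0<\gamma<d$, and assume that $C_0^{-1}\le|z|^{d+\gamma}p(z)\le C_0$ for all $z\ne0$. There are $c,\rho_*>0$, depending only on $d,\gamma,C_0$, such that for every $\rho\in(0,\rho_*]$ and all large $L$,
\[
\rho_0\ge c\rho\qquad\text{whenever}\qquad
0<T\le\begin{cases}c\rho^{\gamma/d}&\text{if }\gamma<2,\\ \rho&\text{if }\gamma\ge2.\end{cases}
\]
\end{thm}

The critical temperature of the gas on the complete graph \cite{To,Pe} is
\[
\mf(\rho)=\frac{1-2\rho}{\log\frac{1-\rho}\rho},\qquad \mf(\tfrac12)=\tfrac12 .
\]

\begin{thm}[Spread-out hopping]\label{thm:spread}
Let $0<\gamma<2d$ and $p(z)=Z_R^{-1}(R+|z|)^{-d-\gamma}$ for $z\neq0$, where $R\ge1$ and $Z_R$ is the normalization. Fix $\rho\in(0,1)$ and $0<T_0<\mf(\rho)$. There are $c>0$ and $R_0$ such that, for every $R\ge R_0$ and all large $L$, we have $\rho_0\ge c$
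\begin{itemize}
\item[(a)] for all $0<T\le T_0$, if $\gamma<d$;
\item[(b)] for all $0<T\le L^{-d}$, if $d\le\gamma<2d$.
\end{itemize}
\end{thm}

In both theorems the threshold on $L$ does not depend on $T$. The bounds therefore pass to the ground states obtained as $T\downarrow0$. Both theorems follow from a criterion that holds for any $p$. Let
\begin{equation}\label{theta}
\theta(\ell)=\frac1{\rho\ell^d}+\frac{T}{\rho\,\ell^{2d}\,p_*(6\ell)}+\frac{\rho+|\mu|+e(\ell)}{\rho^2\,\ell^{3d}\,p_*(6\ell)} .
\end{equation}

\begin{prop}[Finite-size criterion]\label{prop:crit}
There is $c_d\in(0,1)$, depending only on $d$, with the following property. Let $\lambda\in(0,1]$, let $\ell_0$ be an integer with $1\le\ell_0\le L/2$, and put $\ell_j=2^j\ell_0$. If
\[
\low(\ell_0)\ge\lambda\rho\qquad\text{and}\qquad\sum_{j\ge0:\ 2\ell_j\le L}\theta(\ell_j)^{1/6}\le c_d\lambda^{3/2},
\]
then $\rho_0\ge c_d\lambda^3\rho$.
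\end{prop}

\subsection{Comments on the range of the parameters}
\begin{itemize}
\item For $d\in\{1,2\}$ and $\gamma\ge d$, condensation at fixed $T>0$ is excluded by the Mermin--Wagner argument, which is not affected by $\mu$; see \cite{Br}.
\item For $\gamma<2$, the power $\rho^{\gamma/d}$ is the order of the critical temperature of the ideal gas with the same hopping. For $\gamma\ge2$ we do not expect our range of $T$ to be optimal.
\item For $d=1$, Theorem \ref{thm:spread} gives ordered ground states for all $\alpha<3$. The physics literature predicts such order only in this range \cite{MGG}.
\item Exchanging $a_x$ and $a_x^*$ replaces $\rho$ by $1-\rho$ and changes $\rho_0$ by at most $|\Lambda|^{-1}$. So Theorem \ref{thm:dilute} also applies near $\rho=1$.
\item For a fixed kernel that is not spread out, intermediate densities are not covered. We also do not treat the canonical ensemble or the continuum gas.
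\end{itemize}

\section{Proof of Theorems \ref{thm:dilute} and \ref{thm:spread}}\label{sec:main}

\subsection{Heuristics for the criterion}
This paragraph is only a guide and is not used in the proofs. A coherent box of side $\ell$ holds about $\bar n=\rho\ell^d$ particles in one mode. The long jumps couple the modes of two nearby boxes with strength $g\approx\ell^dp_*(6\ell)$, so that a phase difference $\varphi$ costs an energy $g\bar n\varphi^2$. The phases should lock if three conditions hold. They must be well defined, which means $\bar n\gg1$. The coupling must dominate the temperature, which means $g\bar n\gg T$. It must also dominate the energy needed to observe the phases, which is about $(\rho+|\mu|+e(\ell))/\bar n$. These are the three terms of \eqref{theta}.

\subsection{Energy estimates}

\begin{lem}\label{lem:energy}
Suppose that $TS(\omega)\le\frac12\av K+D|\Lambda|$. Then $\av K\le2(\rho^2+D)|\Lambda|$, and
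\[
-\frac D\rho\le\mu\le\frac{\rho'^2+D}{\rho'-\rho}\qquad\text{for every }\rho'\in(\rho,1].
\]
\end{lem}

\begin{proof}
For $\rho'\in[0,1]$ consider the pure product state with factors $\sqrt{1-\rho'}\,|0\rangle+\sqrt{\rho'}\,|1\rangle$. In this state $h_{xy}$ has expectation $2\rho'^2$. The variational principle gives $\av K-\mu\rho|\Lambda|-TS(\omega)\le(\rho'^2-\mu\rho')|\Lambda|$, and hence
\[
\frac{\av K}{2|\Lambda|}+\mu(\rho'-\rho)\le\rho'^2+D .
\]
Take $\rho'=\rho$, then $\rho'=0$, then $\rho'>\rho$, and use $K\ge0$.
\end{proof}

\subsection{The dilute gas}
Here constants depend only on $d,\gamma,C_0$. Put $\bar\gamma=\min(\gamma,2)$. For $\ell\ge2$, the quantity $e(\ell)$ is of order $\ell^{-\gamma}$, $\ell^{-2}\log\ell$ or $\ell^{-2}$, according as $\gamma<2$, $\gamma=2$ or $\gamma>2$. Moreover
\begin{equation}\label{disp}
\varepsilon(k)\gtrsim e(1/|k|)\gtrsim|k|^{\bar\gamma},\qquad k\in[-\pi,\pi]^d\setminus\{0\}.
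\end{equation}
For small $k$ this follows by keeping the terms with $|z|\le1/(d|k|)$, for which $1-\cos k\cdot z\gtrsim(k\cdot z)^2$. For the other $k$ the nearest neighbours suffice.

Let $A\geq1$ be a large constant, and let $\rho$ be small depending on $A$. Define a length $r$ and a temperature $T_0$ by
\[
\rho r^d=A,\quad T_0=r^{-\gamma}\quad\text{if }\gamma<2;\qquad\qquad
e(r)=A\rho,\quad T_0=\rho\quad\text{if }\gamma\ge2 .
\]
In both cases $r\to\infty$ as $\rho\to0$. We claim that, with constants independent of $A$,
\begin{equation}\label{scales}
\rho r^d\ge A,\qquad
\rho+\frac{T_0^{1+d/\bar\gamma}}\rho\lesssim\frac{e(r)}A,\qquad
\frac{T_0}{\rho r^{d-\gamma}}+\frac{e(r)}{\rho^2r^{2d-\gamma}}\lesssim\frac1A .
\end{equation}
If $\gamma<2$, substitute $\rho=Ar^{-d}$ and $e(r)\asymp r^{-\gamma}$, and take $\rho$ so small that $r^{d-\gamma}\ge A^2$. If $\gamma\ge2$, then $d\ge3$ and $T_0^{1+d/2}/\rho\le\rho=e(r)/A$. In this case $\rho r^d=e(r)r^d/A\gtrsim r^{d-\gamma}/A$, which exceeds $A$ for small $\rho$. The left side of the last inequality in \eqref{scales} is then at most $2r^{\gamma-d}$. This proves the claim.

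Let $0<T\le T_0$. We bound the entropy by that of free bosons. Our Hilbert space is the subspace of the bosonic Fock space over $\ell^2(\Lambda)$ with at most one particle per site. This embedding changes neither $S(\omega)$ nor $\nu(k)$. Put $s=e(r)/A$, and apply the variational principle on Fock space to the free Hamiltonian with dispersion $\varepsilon(k)/2+s$ at temperature $T_0$. We obtain
\[
TS(\omega)\le T_0S(\omega)\le\tfrac12\av K+D|\Lambda|,\qquad
D=s\rho-\frac{T_0}{|\Lambda|}\sum_k\log\big(1-e^{-(\varepsilon(k)/2+s)/T_0}\big).
\]
The last term is a Riemann sum of a continuous function. By \eqref{disp}, its limit as $L\to\infty$ is $\lesssim T_0^{1+d/\bar\gamma}$. So \eqref{scales} gives $D\lesssim\rho e(r)/A$ for all $L$ above a threshold that does not depend on $T$. Lemma \ref{lem:energy}, with $\rho'=2\rho$, yields
\begin{equation}\label{Kmu}
\frac{\av K}{|\Lambda|}\lesssim\frac{\rho\,e(r)}A,\qquad|\mu|\lesssim\frac{e(r)}A .
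\end{equation}

Set $\ell_0=\lceil r\rceil\le2r$. If $|k|>1/(4d\ell_0)$, then $\varepsilon(k)\gtrsim e(8dr)\ge(8d)^{-2}e(r)$. Hence \eqref{Kmu} gives $\rho-\low(\ell_0)\lesssim\rho/A$. For $\ell\ge\ell_0$ we have $p_*(6\ell)\gtrsim\ell^{-d-\gamma}$ and $e(\ell)\le e(r)$. By \eqref{scales} and \eqref{Kmu},
\[
\theta(\ell)\lesssim\frac1{\rho\ell^d}+\frac{T_0}{\rho\ell^{d-\gamma}}+\frac{e(r)}{\rho^2\ell^{2d-\gamma}}
\lesssim\frac1A\Big(\frac r\ell\Big)^{d-\gamma}.
\]
Therefore $\sum_j\theta(\ell_j)^{1/6}\lesssim A^{-1/6}$. We now fix $A$ so large that Proposition \ref{prop:crit} applies with $\lambda=\frac12$. It gives $\rho_0\ge c_d\rho/8$. Since $T_0=(\rho/A)^{\gamma/d}$ when $\gamma<2$, Theorem \ref{thm:dilute} follows. \qed

\subsection{Spread-out hopping}
Here constants depend on $d,\gamma,\rho,T_0$, but not on $R$. In both (a) and (b) we have $T\le T_0$ for large $L$. Lemma \ref{lem:energy}, with $D=T_0\log2$ and $\rho'=1$, gives $|\mu|\lesssim1$.

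For small $s\geq0$ let $S_s$ be the entropy of the one-site state
$\left(\begin{smallmatrix}1-\rho&s\\ s&\rho\end{smallmatrix}\right)$.
Its eigenvalues are $\frac12\pm((\frac12-\rho)^2+s^2)^{1/2}$. Hence $S_s\le S_0$, and $S_0-S_s=s^2/\mf(\rho)+o(s^2)$ as $s\to0$. Since $T_0<\mf(\rho)$, we can fix $s$ and $\lambda\in(0,1]$ such that
\[
s^2-T_0(S_0-S_s)=4\lambda\rho .
\]
The product of these one-site states has density $\rho$ and gives $Q$ the expectation $\bar ps^2|\Lambda|$. By subadditivity $S(\omega)\le S_0|\Lambda|$. So the variational principle gives, for large $L$,
\begin{equation}\label{Qlow}
\frac{\av Q}{|\Lambda|}\ge\bar ps^2-T(S_0-S_s)\ge3\lambda\rho .
\end{equation}

Let $\hat p(k)=1-\varepsilon(k)$. Then $\av Q=\sum_k(\bar p-\varepsilon(k))\nu(k)\le\sum_k\hat p(k)\nu(k)$. Since $Z_R\asymp R^{-\gamma}$, we have $\sum_z|p(z+\mathbf e)-p(z)|\lesssim1/R$ for each coordinate vector $\mathbf e$. Summation by parts gives $|\hat p(k)|\lesssim1/(R|k|)$. We can therefore fix $\epsilon>0$, independent of $R$, such that with $\ell_0=\lfloor\epsilon R\rfloor$ we have $|\hat p(k)|\le\lambda$ for all $|k|>1/(4d\ell_0)$. Together with \eqref{Qlow}, this shows that $\low(\ell_0)\ge\lambda\rho$.

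For large $R$ and $\ell\ge\ell_0$ we have $p_*(6\ell)\gtrsim R^\gamma\ell^{-d-\gamma}$, so that
\[
\theta(\ell)\lesssim\ell^{-d}+TR^{-\gamma}\ell^{\gamma-d}+R^{-\gamma}\ell^{\gamma-2d}.
\]
In case (a) this is $\lesssim R^{-d}(R/\ell)^{d-\gamma}$. In case (b) we have $T\le\ell^{-d}$ for $\ell\le L$, and the bound is $\lesssim R^{-d}(R/\ell)^{2d-\gamma}$. In both cases the sum in Proposition \ref{prop:crit} is $\lesssim R^{-d/6}$. The proposition applies for large $R$, and Theorem \ref{thm:spread} follows. \qed

\section{Proof of the finite-size criterion}\label{sec:crit}

From now on constants depend only on $d$. For a probability $q$ on $\Lambda$ we write $q^z(x)=q(x-z)$, and we define
\[
m(q)=\av{|X(q)|}.
\]
This is the quantity that we follow through the scales. By translation invariance $m(q^z)=m(q)$.

For an integer $\ell$ with $1\le\ell\le L/2$, let $\chi_\ell$ be the uniform probability on $\{0,\dots,\ell-1\}^d$ and let $q_\ell=\chi_\ell*\chi_\ell$. It is supported in $B_\ell=\{0,\dots,2\ell-2\}^d$, and
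\begin{equation}\label{q}
\|q_\ell\|_\infty\le\ell^{-d},\qquad(2\ell)^{-d}\le\|q_\ell\|_2^2\le\ell^{-d}.
\end{equation}
Young's inequality gives $\|q_\ell-q_\ell^z\|_2\le\|\chi_\ell-\chi_\ell^z\|_1\|\chi_\ell\|_2\lesssim\min(1,|z|/\ell)\,\ell^{-d/2}$. Consequently $u_\ell=q_\ell/\|q_\ell\|_2$ satisfies
\begin{equation}\label{u}
\|u_\ell\|_\infty^2\le2^d\ell^{-d},\qquad\mathcal E(u_\ell)\lesssim e(\ell),\qquad
\av{a(u_\ell)^*a(u_\ell)}\le\rho\|u_\ell\|_1^2\le\rho(2\ell)^d .
\end{equation}

\subsection{The first box}

\begin{lem}\label{lem:first}
If $2\ell\le L$, $\rho\ell^d\ge1$ and $\low(\ell)\ge\lambda\rho$, then $m(q_\ell)\ge c_1\lambda^{3/2}\rho^{1/2}$, where $c_1>0$ depends only on $d$.
\end{lem}

\begin{proof}
Let $\hat q(k)=\sum_xq_\ell(x)e^{ik\cdot x}$. If $|k|\le1/(4d\ell)$, then $|k\cdot x|\le\frac12$ on $B_\ell$, so $|\hat q(k)|^2\ge\frac12$. By \eqref{X2} and translation invariance,
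\[
\av{X(q_\ell)^2}\ge\frac1{|\Lambda|}\sum_k|\hat q(k)|^2\nu(k)\ge\frac{\lambda\rho}2 .
\]
Next we bound the fourth moment. Put $b=a(u_\ell)$ and $N_B=\sum_{x\in B_\ell}n_x$. The Cauchy--Schwarz inequality gives $b^*b\le N_B$, and then $bb^*\le N_B+1$ by \eqref{comm}. Since $b$ lowers $N_B$ by one and $b^*$ raises it by one, $\|(b+b^*)^2\psi\|\le4\|(N_B+2)\psi\|$ for every vector $\psi$. By Lemma \ref{lem:corr} below, $\av{N_B^2}\le\rho|B_\ell|+2\rho^2|B_\ell|^2$. Hence
\[
\av{X(q_\ell)^4}\le16\|q_\ell\|_2^4\,\av{(N_B+2)^2}\lesssim\rho^2 .
\]
We conclude with H\"older's inequality in the form $\av{|X|}\ge\av{X^2}^{3/2}\av{X^4}^{-1/2}$.
\end{proof}

\subsection{Doubling the box}

\begin{lem}[Multi-scale step]\label{lem:multi}
Assume that $2\ell\le L$ and $\rho\ell^d\ge1$. For every probability $q'$ on $\Lambda$ whose support has diameter at most $4\ell$,
\[
m(q')\ge m(q_\ell)-C_1\rho^{1/2}\theta(\ell)^{1/6},
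\]
where $C_1$ depends only on $d$.
\end{lem}

\begin{proof}
Write $q=q_\ell$. We compare $q$ with $q'$ through the two-step average $q*q'$. On the one hand $X(q*q')=\sum_xq(x)X((q')^x)$, so $m(q*q')\le m(q')$ by the triangle inequality. On the other hand $X(q*q')=\sum_zq'(z)M_z$, where $M_z=X(q^z)$. These operators commute, and
\[
\Big(\sum_zq'(z)|M_z|\Big)^2-\Big(\sum_zq'(z)M_z\Big)^2=2\sum_{z,z'}q'(z)q'(z')\,(M_zM_{z'})_- .
\]
We use $s-t\le(s^2-t^2)^{1/2}$ for $s\ge t\ge0$, and then Jensen's inequality. This gives
\begin{equation}\label{step}
m(q')\ge m(q*q')\ge m(q)-\Big(2\max_{z,z'\in\operatorname{supp}q'}\av{(M_zM_{z'})_-}\Big)^{1/2}.
\end{equation}

Fix $z,z'$ in the support of $q'$, and let $u=u_\ell^z$ and $v=u_\ell^{z'}$. If $u(x)v(y)\ne0$, then $x$ and $y$ are at distance at most $6\ell$. By \eqref{u}, the hypotheses of Lemma \ref{lem:align} below hold with
\[
g=2^{-d-1}\ell^dp_*(6\ell),\qquad\bar n=\rho(2\ell)^d .
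\]
As $\ell^{-d}\le\rho$, the constant in \eqref{kappa} satisfies $\kappa\lesssim\rho+|\mu|+e(\ell)$. So the quantity $\vartheta$ of that lemma is $\lesssim\theta(\ell)$, and
\[
\av{(M_zM_{z'})_-}=\|q\|_2^2\,\av{(X(u)X(v))_-}\lesssim\ell^{-d}\,\bar n\,\theta(\ell)^{1/3}\lesssim\rho\,\theta(\ell)^{1/3}.
\]
Inserting this in \eqref{step} proves the lemma.
\end{proof}

\subsection{Conclusion}
Assume the hypotheses of Proposition \ref{prop:crit}, with $c_d=\min(\frac12,\,c_1/2C_1,\,c_1^2/12)$. Since $\theta(\ell_0)\le1$, we have $\rho\ell_j^d\ge1$ for all $j$. Let $j_*$ be the largest index with $2\ell_{j_*}\le L$, and let $\pi$ be the uniform probability on $\Lambda$. For $j<j_*$ apply Lemma \ref{lem:multi} with $\ell=\ell_j$ and $q'=q_{\ell_{j+1}}$. For $j=j_*$ apply it with $q'=\pi$, which is allowed because $L<4\ell_{j_*}$. Summing, and using Lemma \ref{lem:first},
\[
m(\pi)\ge c_1\lambda^{3/2}\rho^{1/2}-C_1\rho^{1/2}\sum_{j\le j_*}\theta(\ell_j)^{1/6}\ge\tfrac12c_1\lambda^{3/2}\rho^{1/2}.
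\]
By \eqref{X2}, $m(\pi)^2\le2\rho_0+|\Lambda|^{-1}$. Finally $|\Lambda|^{-1}\le\rho\,\theta(\ell_0)\le c_d\lambda^3\rho$. Thus
\[
2\rho_0\ge(c_1^2/4-c_d)\lambda^3\rho\ge2c_d\lambda^3\rho ,
\]
and Proposition \ref{prop:crit} is proved. \qed

\section{Technical lemmas}\label{sec:tech}

In Subsections \ref{ss:twist}--\ref{ss:align} all constants are absolute. We fix $u,v:\Lambda\to[0,\infty)$ with $\|u\|_2=\|v\|_2=1$, and $g>0$ such that
\begin{equation}\label{g}
g\,\big(u(x)v(y)+v(x)u(y)\big)\le p_L(x-y)\qquad\text{for all }x\ne y .
\end{equation}
The supports of $u$ and $v$ may overlap. We write $b_1,X_1,Y_1$ for $a(u),X(u),Y(u)$, and $b_2,X_2,Y_2$ for $a(v),X(v),Y(v)$. Thus $b_i=\frac12(X_i+iY_i)$. We also put
\begin{equation}\label{kappa}
\kappa=\rho+|\mu|+\mathcal E(u)+\mathcal E(v)+\|u\|_\infty^2+\|v\|_\infty^2 .
\end{equation}

\subsection{Twisting the long jumps}\label{ss:twist}
For $w\in\mathbb C$ with $|w|=1$, let
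\[
W_w=g\big((w-1)\,b_1^*b_2+(\bar w-1)\,b_2^*b_1\big).
\]

\begin{lem}\label{lem:twist}
Let $\omega_1,\dots,\omega_J$ be nonnegative operators whose sum $\omega'$ is a state with $S(\omega')\ge S(\omega)$. For any $w_1,\dots,w_J$ of modulus one,
\[
\sum_j\Tr\omega_jW_{w_j}\le T\log J+\Tr(\omega'-\omega)H .
\]
\end{lem}

\begin{proof}
We first prove the diamagnetic inequality (compare \cite{Si})
\begin{equation}\label{dia}
\Tr e^{-(H-W_w)/T}\le\Tr e^{-H/T}.
\end{equation}
For $x\ne y$, the coefficient of $a_x^*a_y$ in $-H+W_w$ is
\[
\big[p_L(x-y)-g\,u(x)v(y)-g\,v(x)u(y)\big]+gw\,u(x)v(y)+g\bar w\,v(x)u(y).
\]
By \eqref{g} its modulus is at most $p_L(x-y)$, which is the coefficient in $-H$. The diagonal part of $W_w$ is $2g(\re w-1)\sum_xu(x)v(x)n_x\le0$. So, for a large scalar $C$ and in the occupation basis, each entry of $C-H+W_w$ is bounded in modulus by the corresponding entry of $C-H$. Expanding the exponentials gives \eqref{dia}.

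Let $\pi_j=\Tr\omega_j$, and $\sigma_j=\omega_j/\pi_j$ when $\pi_j>0$. By the variational principle and \eqref{dia},
\[
TS(\sigma_j)-\Tr\sigma_j(H-W_{w_j})\le T\log\Tr e^{-H/T}=TS(\omega)-\Tr\omega H .
\]
Average with the weights $\pi_j$, and use $\sum_j\pi_jS(\sigma_j)\ge S(\omega')-\log J\ge S(\omega)-\log J$.
\end{proof}

\subsection{The energy cost of a measurement}\label{ss:cost}
We use von Neumann's measurement with a Gaussian pointer \cite{vN}. Let $\delta\ge1$ and $G(s)=(2\pi\delta^2)^{-1/4}e^{-s^2/4\delta^2}$, so that $G^2$ is the centred normal density of variance $\delta^2$. We have $\int G(\xi-s)G(\xi-s')\,d\xi=e^{-(s-s')^2/8\delta^2}$. Hence, for a self-adjoint $A$ and any operator $O$,
\begin{equation}\label{Phi}
\Phi_A(O):=\int G(\xi-A)\,O\,G(\xi-A)\,d\xi=e^{-t\ad_A^2}(O)=\mathbf E\big[e^{isA}Oe^{-isA}\big].
\end{equation}
Here $\ad_A=[A,\cdot\,]$, $t=1/8\delta^2$, and $s$ is a centred normal variable of variance $1/4\delta^2$. Put
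\[
\omega'=\Phi_{Y_2}\Phi_{Y_1}\Phi_{X_2}\Phi_{X_1}(\omega).
\]
It is an average of unitary conjugates of $\omega$, so $S(\omega')\ge S(\omega)$.

\begin{lem}\label{lem:cost}
We have $\Tr(\omega'-\omega)H\lesssim\kappa/\delta^2$.
\end{lem}

\begin{proof}
By duality $\Tr\omega'H=\av{\Psi_t(H)}$, where $\Psi_t=\Phi_{X_1}\Phi_{X_2}\Phi_{Y_1}\Phi_{Y_2}$. Write $u_x=u(x)$ and $v_x=v(x)$, and let $\mathcal D_u=\ad_{X(u)}^2+\ad_{Y(u)}^2$.

Each $\ad_A$ with $A\in\{X_1,X_2,Y_1,Y_2\}$ preserves the space of operators supported on a pair $\{x,y\}$. On this space its norm is at most $2(u_x+u_y+v_x+v_y)$. The maps $e^{-t\ad_A^2}$ are contractions, by \eqref{Phi}. So Taylor's formula in $t$ gives, for $O$ supported on $\{x,y\}$,
\[
\big\|\Psi_t(O)-O+t(\mathcal D_u+\mathcal D_v)O\big\|\lesssim t^2\,(u_x^4+u_y^4+v_x^4+v_y^4)\,\|O\| .
\]
The same holds for a single site. Summing over the terms of \eqref{H}, the total remainder is $\lesssim t^2(1+|\mu|)(\|u\|_\infty^2+\|v\|_\infty^2)\lesssim t\kappa$.

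It remains to bound the first-order term. From $[a_x,a_x^*]=1-2n_x$ and $[a_x,n_x]=a_x$ we compute, for $x\ne y$,
\[
\mathcal D_u(n_x)=u_x^2(8n_x-4),\qquad
\mathcal D_u(a_x^*a_y)=4(u_x^2+u_y^2)\,a_x^*a_y-4u_xu_y(1-2n_x)(1-2n_y).
\]
Since $h_{xy}=n_x+n_y-a_x^*a_y-a_y^*a_x$, this gives
\begin{align*}
-\av{\mathcal D_uh_{xy}}
&=(u_x^2+u_y^2)\big(4-8\rho+8\re\av{a_x^*a_y}\big)-8u_xu_y\big(1-4\rho+4\av{n_xn_y}\big)\\
&\le4(u_x-u_y)^2+32\rho\,u_xu_y .
\end{align*}
Also $\mu\av{\mathcal D_uN}=\mu(8\rho-4)\le4|\mu|$. Therefore $-\av{\mathcal D_uH}\le4\mathcal E(u)+16\rho+4|\mu|$. The same bound holds for $v$, and the lemma follows.
\end{proof}

\subsection{Alignment lemma}\label{ss:align}

\begin{lem}\label{lem:align}
Assume \eqref{g}, and let $\bar n\ge\max\{1,\av{b_1^*b_1},\av{b_2^*b_2}\}$. Then
\[
\av{(X_1X_2)_-}\lesssim\bar n\,\vartheta^{1/3},\qquad\text{where}\quad
\vartheta=\frac1{\bar n}+\frac T{g\bar n}+\frac\kappa{g\bar n^2}.
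\]
\end{lem}

\begin{proof}
By \eqref{X2} we have $\av{|X_1X_2|}\le3\bar n$, so we may assume that $\vartheta\le1$. Choose
\[
\delta=\vartheta^{1/3}\bar n^{1/2},\qquad J=\lceil\vartheta^{-1/3}\rceil+1 .
\]
Since $\vartheta\ge1/\bar n$, we have $1\le\delta^2\le\bar n$.

\emph{Step 1: the measurement.} For $\xi,\eta\in\RR^2$ define
\[
\omega_\xi=V_\xi\,\omega\,V_\xi,\quad V_\xi=\prod_{i=1}^2G(\xi_i-X_i),\qquad
\omega_{\xi,\eta}=V'_\eta\,\omega_\xi V'_\eta,\quad V'_\eta=\prod_{i=1}^2G(\eta_i-Y_i).
\]
Then $\iint\omega_{\xi,\eta}\,d\xi\,d\eta=\omega'$. For an operator-valued function $F(\xi,\eta)$ set
\[
\EE[F]=\iint\Tr\big(\omega_{\xi,\eta}F(\xi,\eta)\big)\,d\xi\,d\eta,\qquad\|F\|_\EE=\EE[F^*F]^{1/2}.
\]
The functional $\EE$ is positive and normalized, so the Cauchy--Schwarz and triangle inequalities hold. On scalar functions it is an ordinary expectation.

The density of $\xi$ is $\av{V_\xi^2}$. Thus $\xi$ has the law of $(X_1,X_2)$ under $\omega$, plus two independent centred normal variables. The product $\xi_1\xi_2$ then has conditional mean $X_1X_2$, and Jensen's inequality gives
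\begin{equation}\label{jensen}
\av{(X_1X_2)_-}\le\EE[(\xi_1\xi_2)_-].
\end{equation}

\emph{Step 2: the outcomes approximate the operators.} Put $\zeta_i=\frac12(\xi_i+i\eta_i)$. We claim that
\begin{equation}\label{approx}
\|b_i-\zeta_i\|_\EE\le2\delta,\qquad\|b_i\|_\EE+\|\zeta_i\|_\EE\lesssim\bar n^{1/2}.
\end{equation}
Since $Y_i$ commutes with $V'_\eta$, we have $\|Y_i-\eta_i\|_\EE=\delta$. In the same way
\[
\int\Tr\big(\omega_\xi(X_i-\xi_i)^2\big)\,d\xi=\delta^2 .
\]
By \eqref{Phi}, integrating $\omega_{\xi,\eta}$ over $\eta$ amounts to conjugating $\omega_\xi$ by $U=e^{i(s_1Y_1+s_2Y_2)}$ and averaging over independent normal variables $s_1,s_2$ of variance $1/4\delta^2$. By \eqref{comm}, $\|[Y_j,X_i]\|\le2$, so $\|U^*X_iU-X_i\|\le2(|s_1|+|s_2|)$. It follows that $\|X_i-\xi_i\|_\EE\le\delta+2/\delta\le3\delta$. This proves the first bound in \eqref{approx}.

For the second, $\omega'$ is the average of $U\omega U^*$, where $U$ is now a product of four unitaries $e^{is_AA}$ with $A\in\{X_1,X_2,Y_1,Y_2\}$. By \eqref{comm}, $\|U^*b_iU-b_i\|\le\sum_A|s_A|$. Hence $\|b_i\|_\EE\le\bar n^{1/2}+2/\delta\lesssim\bar n^{1/2}$. Finally $\|\zeta_i\|_\EE\le\|b_i\|_\EE+2\delta\lesssim\bar n^{1/2}$.

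\emph{Step 3: the twist.} Let $w_1,\dots,w_J$ be the $J$-th roots of unity. Choose one of them, $w=w(\xi,\eta)$, measurably and so that
\[
\re(w\bar\zeta_1\zeta_2)\ge|\zeta_1\zeta_2|\cos(\pi/J).
\]
Let $\omega_j$ be the integral of $\omega_{\xi,\eta}$ over the set $\{w=w_j\}$. Lemmas \ref{lem:twist} and \ref{lem:cost} give
\[
2g\re\EE\big[(w-1)\,b_1^*b_2\big]=\sum_j\Tr\omega_jW_{w_j}\le T\log J+C\kappa/\delta^2 .
\]
We have $b_1^*b_2-\bar\zeta_1\zeta_2=(b_1-\zeta_1)^*b_2+\bar\zeta_1(b_2-\zeta_2)$. By \eqref{approx}, replacing $b_1^*b_2$ by $\bar\zeta_1\zeta_2$ changes the expectation by at most $C\delta\bar n^{1/2}$. Since also $\EE|\zeta_1\zeta_2|\lesssim\bar n$, we obtain
\begin{equation}\label{mis}
\EE\big[|\zeta_1\zeta_2|-\re(\bar\zeta_1\zeta_2)\big]
\lesssim\frac{\bar n}{J^2}+\delta\bar n^{1/2}+\frac{T\log J}g+\frac\kappa{g\delta^2}
\lesssim\bar n\,\vartheta^{1/3}.
\end{equation}
The last inequality uses $T/g\le\bar n\vartheta$, $\kappa/g\le\bar n^2\vartheta$ and the choice of $\delta$ and $J$.

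To conclude, note that $\xi_1\xi_2=2\re(\zeta_1\zeta_2)+2\re(\bar\zeta_1\zeta_2)$. Therefore
\[
(\xi_1\xi_2)_-\le2\big(|\zeta_1\zeta_2|-\re(\bar\zeta_1\zeta_2)\big),
\]
and the lemma follows from \eqref{jensen} and \eqref{mis}.
\end{proof}

\subsection{A bound on density correlations}
The last lemma combines the duplication of variables of \cite{Gi} with a loop expansion in the style of \cite{AN,Ue}, much as in the double-dimer model. We claim no novelty for it, and give the proof for completeness.

\begin{lem}\label{lem:corr}
For $x\ne y$ we have $|\av{n_xn_y}-\rho^2|\le|\av{a_x^*a_y}|^2$. In particular $\av{n_xn_y}\le2\rho^2$.
\end{lem}

\begin{proof}
Take two copies of the system in the state $\omega\otimes\omega$, and mark the operators of the second copy with a prime. Let $\Delta_x=n_x-n_x'$ and $F_x=a_x^*a_x'+a_x'^*a_x$. Since $\omega$ commutes with $N$,
\[
\av{\Delta_x\Delta_y}=2\big(\av{n_xn_y}-\rho^2\big),\qquad\av{F_xF_y}=2|\av{a_x^*a_y}|^2 .
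\]
So it suffices to show that $|\av{\Delta_x\Delta_y}|\le\av{F_xF_y}$.

Call a site \emph{single} if its total occupation $n+n'$ equals $1$. Its \emph{colour} is the copy to which the particle belongs. Both $\Delta_x$ and $F_x$ vanish unless $x$ is single. If $x$ is single, $\Delta_x=\pm1$ reads its colour and $F_x$ reverses it.

Write $e^{-(H+H')/T}=e^{(\mu-\bar p)(N+N')/T}e^{(Q+Q')/T}$ and expand the second factor in a power series. Each of the two traces becomes a sum, with the same nonnegative weights, over an initial total occupation and a finite sequence of ordered pairs $(z,z')$. The step $(z,z')$ applies $a_z^*a_{z'}+a_z'^*a_{z'}'$ and moves one unit of total occupation from $z'$ to $z$. These data determine the whole history of the total occupation. It must stay in $\{0,1,2\}$ and return to its initial value, so we regard time as periodic. It remains to sum over the colours. According to the total occupations of $(z,z')$, a step is of one of the following types.
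\begin{itemize}
\item $(0,1)\to(1,0)$ or $(1,2)\to(2,1)$: the single site is displaced and keeps its colour.
\item $(1,1)\to(2,0)$: two single sites disappear, and they must have opposite colours.
\item $(0,2)\to(1,1)$: two single sites appear, with opposite colours in either order.
\end{itemize}
Every allowed transition has matrix element $1$. The trajectories of the single sites join into closed loops, say $M$ of them. The colour changes along a loop exactly where the loop reverses its direction in time. This happens an even number of times, so each loop has two admissible colourings.

Now insert the observable at time $0$. If $x$ or $y$ is not single, both sums over the colours vanish. If they lie on different loops, both sums vanish again: for $\Delta_x\Delta_y$ by reversing the colours of one loop, and for $F_xF_y$ because a loop with one extra colour change has no admissible colouring. If they lie on the same loop, the sum is $\pm2^M$ for $\Delta_x\Delta_y$ and $2^M$ for $F_xF_y$. The inequality thus holds term by term.
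\end{proof}

\end{document}
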